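\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\kt}[1]{\textup{(#1)}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tY}{\widetilde Y}
\newcommand{\hG}{\widehat\Gamma}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\Sym}{Sym}
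\DeclareMathOperator*{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Integral atoms and rationality of K\"uchle fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide the rationality of every smooth K\"uchle fourfold of type \kt{b8}, \kt{b11}, \kt{c1} or \kt{c6}. Those of type \kt{c1} are never rational. A fourfold of one of the other types is rational if and only if it carries an integral Hodge class satisfying an explicit congruence, and the rational members are dense in their family. Necessity comes from the Stokes structure of the quantum connection on topological $K$-theory. Sufficiency comes from birational fibrations in sextic del Pezzo surfaces.
\end{abstract}

\maketitle

\section{Introduction}

K\"uchle~\cite{Kuc} listed the Fano fourfolds of index one that are cut out of Grassmannians by homogeneous vector bundles. Fay~\cite{Fay} recently showed that the very general member of four of these families is irrational. We determine exactly which members of those four families are rational.

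Each family consists of the smooth linear sections $X$ of codimension $c$ of a fixed variety $Y\subset G$, the zero locus of a general section of the bundle $\mathcal F$ in Table~\ref{tab}. Let $\cS$ and $\cQ$ be the tautological subbundle and quotient bundle, let $H$ be the hyperplane class, and put
$$A_X=H^4(X,\ZZ)\cap H^{2,2}(X).$$

\begin{theorem}\label{thm:main}
Let $X$ be any smooth K\"uchle fourfold of type \kt{b8}, \kt{b11}, \kt{c1} or \kt{c6}.
\begin{enumerate}
\item In type \kt{c1}, $X$ is irrational.
\item In type \kt{b8}, $X$ is rational if and only if $a\cdot c_2(\cS)$ is odd for some $a\in A_X$.
\item In types \kt{b11} and \kt{c6}, $X$ is rational if and only if $a\cdot c_2(\cQ)$ is prime to $3$ for some $a\in A_X$.
\end{enumerate}
In types \kt{b8}, \kt{b11} and \kt{c6}, the rational members are dense for the analytic topology.
\end{theorem}

For very general $X$, the lattice $A_X$ is the lattice $B_X$ inherited from $Y$, and the conditions in (2) and (3) fail. This case is Fay's theorem. By the density statement, ``very general'' cannot be weakened to ``general'' in three of the four families. In the fourth it can be removed altogether.

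The obstruction in~\cite{Fay} compares transcendental lattices. To treat special members we must also follow the algebraic classes. For a variety $Z$, let $K(Z)\subset H^{\mathrm{even}}(Z,\QQ)$ be the image of topological $K$-theory under the Chern character. It carries a Hodge structure of weight zero and the unimodular Euler form $\chi(x,y)=\int_Zx^\vee y\operatorname{td}(Z)$.

\begin{proposition}[Integral atoms of a rational fourfold]\label{prop:criterion}
Let $X$ be a smooth projective rational fourfold. The big quantum product on its even cohomology converges. At a general parameter, the Stokes decomposition of the quantum connection comes from a semiorthogonal decomposition of $K(X)$ into Hodge sublattices. Every summand of rank greater than two is isomorphic, with its Hodge structure and Euler form, to $K(S)$ for a smooth projective surface $S$ with $K_S$ nef.
\end{proposition}

\begin{table}[htbp]
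\centering
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{@{}ccccccc@{}}
\toprule
Type & $G$ & $\mathcal F$ & $c=h^{3,1}$ & $\dim V_X$ & Basis of $B_X$ & Gram matrix\\
\midrule
\kt{b8} & $\Gr(2,7)$ & $\Sym^2\cS^\vee$ & $3$ & $42$ & $c_2(\cS),\ \frac12c_2(\cQ)$ & $\left(\begin{smallmatrix}8&6\\6&6\end{smallmatrix}\right)$\\
\kt{b11} & $\Gr(2,8)$ & $\cQ^\vee(1)$ & $2$ & $32$ & $e_1,\ e_2,\ e_3$ & $\left(\begin{smallmatrix}2&3&1\\3&9&3\\1&3&2\end{smallmatrix}\right)$\\
\kt{c1} & $\Gr(3,6)$ & $0$ & $5$ & $60$ & $H^2,\ c_2(\cS)$ & $\left(\begin{smallmatrix}42&21\\21&11\end{smallmatrix}\right)$\\
\kt{c6} & $\Gr(3,7)$ & $(\wedge^2\cS^\vee)^{\oplus2}$ & $2$ & $32$ & $H^2,\ c_2(\cQ)$ & $\left(\begin{smallmatrix}61&33\\33&18\end{smallmatrix}\right)$\\
\bottomrule
\end{tabular}
\medskip
\caption{Data from \cite[\S4 and Proposition~6.1]{Fay}. Here $V_X=B_X^\perp\subset H^4(X,\QQ)$. In type \kt{b11}, $c_2(\cS)=e_1+e_3$ and $c_2(\cQ)=e_1+e_2+e_3$.}
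\label{tab}
\end{table}

\subsection*{Related work}
Atoms are due to Katzarkov--Kontsevich--Pantev--Yu~\cite{KKPY}, who also proposed enriching them by integral structures and Euler pairings. Integral transcendental lattices were brought into the theory by Gu\'er\'e~\cite{Gue}, following~\cite{OAI}. Exponents of the quantum connection give another obstruction~\cite{CCK}, which was applied to very general K\"uchle fourfolds of types \kt{c2} and \kt{b10} in~\cite{ACG}. The closest work to ours is~\cite{Fay}. We use its computations of monodromy, quantum spectra and lattices, and its idea of applying Noether's formula to the surface atom.

Proposition~\ref{prop:criterion} rests on Iritani's formal blowup theorem~\cite{IriBl}. Iritani conjectured that this theorem lifts to Stokes structures compatibly with Orlov's decomposition~\cite{IriICM}. Shen--Shoemaker~\cite{ShSh} proved the compatibility for the product that counts only exceptional curves. We prove the form that we need by combining their Mellin--Barnes method with the Birkhoff factorization of \cite[\S5.8]{IriBl} and~\cite{HYZZ}.

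Our rationality constructions follow the strategy of Addington--Hassett--Tschinkel--V\'arilly-Alvarado for cubic fourfolds~\cite{AHTV}. Dense rational loci in a family with irrational members were found by Hassett--Pirutka--Tschinkel~\cite{HPT}. We pass through Fano threefolds of genus $10$, whose rationality over non-closed fields was settled by Kuznetsov--Prokhorov~\cite{KP}. We build them from a point on the Coble cubic of a trivector in nine variables; see \cite{GSW} for this cubic and \cite{KR} for related maps to $\LG(3,6)$. A relation between these threefolds and Coble cubics has also been announced by Faenzi and Verra. The sixfolds $Y$ of types \kt{b11} and \kt{c6} are studied in \cite{IM} and \cite{Kuz}.

\subsection*{Outline}
Section~\ref{sec:atoms} proves Proposition~\ref{prop:criterion}, and Section~\ref{sec:obstruction} turns it into a congruence for Hodge classes. Section~\ref{sec:dp} treats del Pezzo fibrations and trivectors, and Section~\ref{sec:rational} proves that the conditions in Theorem~\ref{thm:main} are sufficient. Section~\ref{sec:results} proves density and completes the proof.

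We work over $\CC$ and take integral cohomology modulo torsion.

\section{Integral Atoms}\label{sec:atoms}

In this section only, $Y$ is an arbitrary smooth connected projective variety of dimension $n$. We write $H(Y)=H^{\mathrm{even}}(Y,\CC)$.

Call a subspace $F\subset H(Y)$ \emph{admissible} if it is spanned by a Hodge sublattice of $K(Y)$ on which $\chi$ is unimodular. If $F'\subset F$ are admissible, we give $F/F'$ the lattice, Hodge structure and form of the $\chi$-orthogonal of $F'$ in $F$. An intermediate subspace is then admissible exactly when its image in $F/F'$ is, and subquotients can be computed in either place. If $K(Y)=\bigoplus A_i$ is a semiorthogonal decomposition into Hodge sublattices, then every partial sum $F$ is admissible and $(F\oplus A_i)/F\simeq A_i$, because the Gram matrix is block triangular.

\subsection{The Stokes decomposition}
Set the Novikov variables to $1$, and write the structure constants of the product $\star_\tau$, for $\tau\in H(Y)$, as a sum $\sum_\beta\Phi_\beta(\tau)$ over numerical curve classes. Let $\omega$ be ample. We call $Y$ \emph{convergent} if a bound $|\Phi_\beta|\le C^{\omega\cdot\beta+1}$ holds on some nonempty open set.

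The function $\Phi_\beta$ is $e^{\tau\cdot\beta}$ times a polynomial of degree $O(\omega\cdot\beta)$. So such a bound then holds on every bounded set, and every bounded set is moved into the domain of normal convergence $\mathcal D_Y$ by subtracting a large multiple of $\omega$. Since $\mathcal D_Y$ is stable under these translations, it is connected and simply connected.

On $\mathcal D_Y\times\CC^*$ we have the flat quantum connection
$$\nabla_\alpha=\partial_\alpha+z^{-1}\alpha\star_\tau,\qquad \nabla_{z\partial_z}=z\partial_z-z^{-1}U(\tau)+\mu,$$
where $U(\tau)$ is quantum multiplication by the Euler vector field and $\mu=(\deg-n)/2$. Let $\mathbf L(\tau,z)$ be its standard fundamental solution. Following \cite{Iri09,GGI}, we attach to $x\in H(Y)$ the flat section
$$s_x=(2\pi)^{-n/2}\,\mathbf L(\tau,z)z^{-\mu}z^{c_1(Y)}\hG_Y\hat x,\qquad \hat x=(2\pi i)^{\deg/2}x.$$
These sections satisfy $(s_x(e^{-\pi i}z),s_y(z))=\chi(x,y)$.

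For $\theta,a\in\RR$, let $F^\theta_{>a}(\tau)$ be the space of $x$ such that $s_x=O(e^{-(a+\varepsilon)/|z|})$ for some $\varepsilon>0$, as $z\to0$ with $\arg z=\theta$. By Perron's theorem, this filtration jumps at the numbers $\Re(ue^{-i\theta})$, where $u$ runs over the eigenvalues of $U(\tau)$ with multiplicity. We call $\theta$ \emph{regular} if distinct eigenvalues give distinct jumps. The next lemma is standard; compare~\cite{SaSh}.

\begin{lemma}\label{lem:stokes}
Let $\theta$ be regular for $\tau$.
\begin{enumerate}
\item If $a$ is not a jump, then $F^\theta_{>a}(\tau)$ is unchanged by small variations of $\tau$.
\item There is a unique decomposition $H(Y)=\bigoplus_uA_u$ such that, for all $\phi\in[\theta,\theta+\pi]$, the space $F^\phi_{>a}$ is the sum of the $A_u$ with $\Re(ue^{-i\phi})>a$.
\item If all $F^\theta_{>a}$ are admissible, then $K(Y)=\bigoplus_u(A_u\cap K(Y))$ is a semiorthogonal decomposition into Hodge sublattices.
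\end{enumerate}
\end{lemma}

\begin{proof}
(1) Moving $\tau$ by $\varepsilon$ changes $|s_x|$ by a factor of at most $e^{C\varepsilon/|z|}$.

(2) Let $A_u$ consist of those $x$ for which $e^{u/z}s_x$ grows subexponentially in both directions $\theta$ and $\theta+\pi$. Its dimension is at least the multiplicity of $u$. For $0\ne x\in A_u$, trigonometric convexity forces the Phragm\'en--Lindel\"of indicator of $e^{u/z}s_x$ to be a multiple of $\sin(\phi-\theta)$ on $[\theta,\theta+\pi]$. At each $\phi$ the indicator also equals $\Re((u-v)e^{-i\phi})$ for some eigenvalue $v$. As $\theta$ is regular, it vanishes identically. Hence the $A_u$ are independent and split every $F^\phi$.

(3) The pairing formula and a dimension count show that $F^{\theta+\pi}_{>-a}$ is the right orthogonal of $F^\theta_{>a}$ when $a$ is not a jump. So $A_u$ is the orthogonal of one step of $F^\theta$ in the next.
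\end{proof}

We call $\bigoplus A_u$ the \emph{Stokes decomposition}, and we call $\tau$ \emph{general} if $U(\tau)$ has the largest possible number of eigenvalues. We say that $Y$ \emph{has integral atoms} if it is convergent and all $F^\theta_{>a}(\tau)$ are admissible, for general $\tau$ and regular $\theta$. We then write $\At(Y)$ for the multiset of graded pieces, viewed as Hodge lattices with bilinear forms. The general points form a connected set, so by Lemma~\ref{lem:stokes} neither the property nor $\At(Y)$ depends on $(\tau,\theta)$.

\subsection{Convergence of formal isomorphisms}
Let $b=(Q_i,t_\alpha)$ be formal coordinates. Consider flat connections
\begin{equation}\label{eq:shape}
\nabla=d+z^{-1}\Bigl(\sum C_i\frac{dQ_i}{Q_i}+\sum C_\alpha dt_\alpha\Bigr)+(\mu-z^{-1}U)\frac{dz}z,
\end{equation}
where $\mu$ is constant, $C_i,C_\alpha,U$ are matrices over $\CC[[b]]$, and the $C_i(0)$ are nilpotent. There is a unique matrix $L=1+O(z^{-1})$ over $\CC[z^{-1}][[b]]$ with $L(0)=1$ such that $L\prod Q_i^{-C_i(0)/z}$ is flat in the directions $b$. It carries solutions of the $z$-equation at $0$ to solutions at $b$.

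\begin{lemma}\label{lem:analytic}
Let $\Psi\colon\nabla\to\nabla'$ be an isomorphism over $\CC[[b,z]]$ of connections \eqref{eq:shape}, and put $G=\Psi|_{b=0}$. Assume that at $b=0$ the $z$-connection is formally a direct sum of regular singular connections twisted by exponentials $e^{-u/z}$. If $\nabla'$ converges near $b=0$, then:
\begin{enumerate}
\item for each $\varepsilon>0$, we have $\|L'^{\pm1}\|\le2e^{\varepsilon/|z|}$ for all small $b$;
\item $\nabla$ converges near $b=0$;
\item if $G^\theta$ is a Borel sum of $G$ defined near $\arg z=\theta$, then $L'G^\theta L^{-1}$ and its inverse are bounded as $z\to0$ in a fixed sector around $\theta$, for all small $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Restrict to a line $b=tv$, and put $w=1/z$ and $R=\sum C'_i(0)$. The coefficients of $L'=\sum L'_kt^k$ satisfy
$$(k+w\operatorname{ad}R)L'_k=-w\sum_{j<k}D_{k-j}L'_j,$$
where $\sum\|D_j\|$ is bounded uniformly for small $v$. If $(\operatorname{ad}R)^m=0$, induction gives
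$$\|L'_k\|\le C^k\prod_{j\le k}\max(1,|w|/j)^m\le(C\varepsilon^{-m})^ke^{m\varepsilon|w|}\qquad(0<\varepsilon\le1).$$
Sum over $k$ for small $t$. For the inverse, use the dual connection.

(2) The series $G$ solves a linear differential equation with slopes $0$ and $1$, so it is Borel summable in all but finitely many directions~\cite{Bal}. Cover the punctured disc by sectors carrying Borel sums $G_k$, one of which is $G^\theta$. Choose the overlaps to be narrow sectors on which $G_k-G_l=O(e^{-c/|z|})$ with $c>0$. A partition of unity in $\arg z$ glues the $G_k$ to an invertible $C^\infty$ matrix $F$ on a disc. Its Taylor series at $0$ is $G$, and $\bar\partial F$ is $O(e^{-c'/|z|})$ with all its derivatives, for any $c'<c$.

By (1), the form $\eta=L'(\bar\partial F\cdot F^{-1})L'^{-1}$ is $C^\infty$ near $(b,z)=(0,0)$ and holomorphic in $b$. The Koszul--Malgrange theorem gives an invertible $C^\infty$ matrix $P$, holomorphic in $b$, with $\bar\partial P=\eta P$. Then $W=P^{-1}L'F$ is holomorphic for $z\ne0$, and at $b=0$ it extends invertibly over $z=0$. So for small $b$ it has a Birkhoff factorization $W=W_+W_-$, holomorphic in $b$, with $W_-=1$ at $z=\infty$ and at $b=0$. We obtain
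$$\Phi W_-=L'F,\qquad \Phi=PW_+\ \text{ invertible and $C^\infty$ near $(0,0)$}.$$

Expand this identity in $b$. By induction on the order, each Taylor coefficient of $W_-$ has moderate growth at $z=0$, and so is a polynomial in $1/z$. Thus we have a formal Birkhoff factorization of $L'G$. Another one is $L'G=\Psi L$, so uniqueness gives $W_-=L$. Hence $L$ converges. The matrices of $\nabla$ are read off from the coefficient of $z^{-1}$ in $L$, so they converge too.

(3) We have $L'G^\theta L^{-1}=(L'G^\theta F^{-1}L'^{-1})\Phi$, and the first factor tends to $1$ by (1).
\end{proof}

\subsection{Blowups}
Let $\varphi\colon\tY\to Y$ be the blowup of a smooth connected subvariety $Z$ of codimension $r\ge2$. Let $\jmath\colon D\to\tY$ be the exceptional divisor, with projection $\pi\colon D\to Z$, and put $p=c_1(\cO_D(1))$. Let $\delta_1,\dots,\delta_r$ be the Chern roots of $\cN_{Z/Y}$. For $j\in\ZZ$ put
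$$u_j=(r-1)e^{-\pi i(2j+1)/(r-1)},\qquad h_j=\frac{\pi i(2j+1)}{r-1}\,c_1(\cN_{Z/Y}).$$

Choose ample classes $\omega_i$ forming a basis of $\operatorname{NS}(Y)_\QQ$. On each of $\tY$, $Y$ and $Z$, weight a curve class by $\prod Q_i^{\omega_i\cdot\beta}$, where $\beta$ is its image in $Y$. We use Iritani's theorem on even cohomology, with the Novikov variable of the exceptional line set to $1$. Homogeneity allows this, and turns his asymptotics into the following form.

\begin{theorem}[{\cite[Theorem~5.18]{IriBl}, \cite[\S2]{IriNotes}}]\label{thm:iritani}
There are an invertible formal change of variables $\tilde\tau\mapsto(\tau,\varsigma_0,\dots,\varsigma_{r-2})$ over $\CC[[Q]]$ and an isomorphism $\Psi$ over $\CC[[Q,\tilde\tau,z]]$ from the quantum connection of $\tY$ to the direct sum of those of $Y$ at $\tau$ and of $Z$ at the $\varsigma_j$. It preserves the pairing $(f(-z),g(z))$. At the origin $Q=\tilde\tau=0$ we have $\tau\in H^{\ge4}(Y)$ and $\varsigma_j\in u_j+h_j+H^{\ge4}(Z)$, and
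$$z^{\deg/2}\Psi_Y(\varphi^*\alpha)=z^d(\alpha+O(z)),\qquad z^{\deg/2}\Psi_{Z,j}(\jmath_*\pi^*\gamma)=\kappa_jz^d(\gamma+O(z))$$
for $\alpha\in H^{2d}(Y)$ and $\gamma\in H^{2d}(Z)$, with constants $\kappa_j\neq0$.
\end{theorem}

\begin{proposition}\label{prop:blowup}
Suppose that $Z$ has integral atoms. Then $\tY$ has integral atoms if and only if $Y$ does, and in that case $\At(\tY)=\At(Y)+(r-1)\At(Z)$.
\end{proposition}

\begin{proof}
\emph{Step 1: convergence.}
By Cauchy estimates, $Y$ is convergent exactly when its connection converges near its base point in Theorem~\ref{thm:iritani}. The same holds for $\tY$. Indeed, by the dimension axiom, a monomial in $Q$ and the coordinates of $H^{\ge4}(\tY)$ appears in a given structure constant for at most one curve class. The degree of that monomial and the ample degree of that class bound each other linearly.

Lemma~\ref{lem:analytic}(2), applied to $\Psi$ or $\Psi^{-1}$, now shows that $Y$ is convergent if and only if $\tY$ is. The change of variables converges as well, since its differential is obtained by applying the connection matrices to the units. From now on we assume convergence.

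\emph{Step 2: asymptotics at the origin.}
For $y\in K(Z)$, let $\iota_m(y)$ be the $K$-theoretic pushforward of $\pi^*y\otimes\cO_D(m)$ to $\tY$. Orlov's semiorthogonal decomposition reads
\begin{equation}\label{eq:orlov}
K(\tY)=\varphi^*K(Y)\oplus\bigoplus_{-r/2\le m<r/2-1}\iota_mK(Z),
\end{equation}
and the embeddings respect Hodge structures and Euler forms.

At the origin we drop the factors $Q_i^{-\omega_i/z}$ from $s_x$. Only curves in the fibres of $\pi$ contribute there. Let $\alpha\in H^{2d}(\tY)$ be a pullback from $Y$, or a class $\jmath_*(p^l\pi^*\gamma)$ with $l\le r-2$. Write its restriction to $D$ as a polynomial $\alpha(p)$, which is constant in the first case and $-\gamma p^{l+1}$ in the second. The fibrewise mirror theorem for $\cO(-1)$ over $\PP^{r-1}$ (see \cite[\S\S3--4]{ShSh}) gives
$$\mathbf L^{-1}\alpha=\alpha+\sum_{k\ge1}\jmath_*\frac{\alpha(p+kz)\prod_{\nu=1}^{k-1}(-p-\nu z)}{\prod_{\nu=1}^k\prod_i(p+\delta_i+\nu z)}.$$

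We use three standard formulas: $(\alpha,\mathbf L(z)v)=(\mathbf L(-z)^{-1}\alpha,v)$; $\pi_*f(p)=\Res f(\lambda)/\prod_i(\lambda+\delta_i)$; and $\hG_{\tY}/\varphi^*\hG_Y=\Gamma(1-p)\prod_i\Gamma(1+\delta_i+p)/\Gamma(1+\delta_i)$, with $p=-[D]$. They yield
\begin{multline}\label{eq:MB}
(2\pi)^{n/2}z^{n/2-d}(\alpha,s_x)=\int_Y\varphi_*\alpha\cdot z^{c_1(Y)}\hG_Y\hat y_0\\
+\int_Zz^{c_1(Y)}\hG_Z\sum_{k\ge0}\Res_{\lambda=-k}\alpha(\lambda)x(\lambda)\,\Gamma(-\lambda)\prod_i\Gamma(\lambda+\delta_i)\,z^{(r-1)\lambda}.
\end{multline}
Here $y_0=y$ and $x(\lambda)=\hat y|_Z$ if $x=\varphi^*y$. If $x=\iota_m(y)$, then $y_0=0$ and $x(\lambda)=\hat y\,e^{2\pi im\lambda}(1-e^{2\pi i\lambda})$.

Let $z\to0$ in a regular direction $\theta$ close to $0$. For $x=\varphi^*y$, the sum of residues is an integral over $\Re\lambda=\frac12$. So $s_x$ has moderate growth, and \eqref{eq:MB} equals
\begin{equation}\label{eq:asy1}
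\int_Y\varphi_*\alpha\cdot z^{c_1(Y)}\hG_Y\hat y+o(1).
\end{equation}

For $x=\iota_m(y)$, use $\Gamma(-\lambda)(1-e^{2\pi i\lambda})=2\pi ie^{\pi i\lambda}/\Gamma(1+\lambda)$. The sum becomes a derivative of the Meijer function $G^{r,0}_{1,r}$, with parameters $(1;\delta_1,\dots,\delta_r)$, at $w=e^{-\pi i(2m+1)}z^{1-r}$. Barnes' expansion \cite[\S5.7]{Luk} states that this function is a nonzero constant times
$$\exp\bigl(-(r-1)w^{1/(r-1)}\bigr)\,w^{(\sum\delta_i-r/2)/(r-1)}\bigl(1+O(w^{-1/(r-1)})\bigr)$$
for $|\arg w|<(r-\frac12)\pi$, locally uniformly in the $\delta_i$. It applies because $|2m+1|\le r-1$. So $e^{u_m/z}s_x$ has moderate growth, and for $\gamma\in H^{2d}(Z)$
\begin{equation}\label{eq:asy2}
(\jmath_*\pi^*\gamma,s_x)=\kappa'_m\,e^{-u_m/z}z^{d-(n-r)/2}\Bigl(\int_Z\gamma\,z^{c_1(Z)}\hG_Ze^{-h_m}\hat y+o(1)\Bigr),\qquad\kappa'_m\ne0.
\end{equation}
By counting dimensions, \eqref{eq:orlov} splits the filtration $F^\theta$ at the origin.

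\emph{Step 3: comparison.}
Define $g\colon H(\tY)\to H(Y)\oplus H(Z)^{r-1}$ by $G^\theta s_x=s_{g(x)}$ at the origin. It preserves the growth filtrations, and we compute the induced maps on graded pieces. Since $\Psi$ preserves the pairing, $(\alpha,s_x)$ is asymptotic to $(G(-z)\alpha,s_{g(x)})$. At $Q=0$ the fundamental solutions of $Y$ and $Z$ are $e^{-\tau/z}$ and $e^{-\varsigma_j/z}$.

Now compare Theorem~\ref{thm:iritani} with \eqref{eq:asy1} and \eqref{eq:asy2}, whose main integrals are polynomials in $\log z$. We find that $g$ induces $\varphi^*y\mapsto y$. For $j\equiv m\pmod{r-1}$, it sends $\iota_m(y)$ to the class $y'$ in the $j$th copy of $H(Z)$ given by $\hat y'=\mathrm{const}\cdot e^{h_j-h_m}\hat y$. Up to a nonzero scalar, this is the tensor product with a power of $\det\cN_{Z/Y}$, which is a Hodge isometry of $K(Z)$.

Choose a point $b$ near the origin, with all $Q_i\ne0$, that gives general parameters for $\tY$, $Y$ and each copy of $Z$. Perturb $\theta$ to make it regular there. Like $G$, the Borel sum $G^\theta$ commutes with the $\omega_i$. Hence $L'G^\theta L^{-1}$ maps $s_x$ to $s_{g(x)}$ at $b$, and by Lemma~\ref{lem:analytic}(3) the map $g$ preserves the growth filtrations at $b$. By Lemma~\ref{lem:analytic}(1), these refine the filtrations at the origin.

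Thus the filtration of $\tY$ refines an admissible filtration with graded pieces $K(Y)$ and $r-1$ copies of $K(Z)$. On these pieces it induces the filtrations of $Y$ and $Z$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Points, curves of positive genus and surfaces with nef canonical class have no quantum corrections. Each has a single integral atom, the whole lattice $K$. Projective spaces are convergent~\cite{Iri07}. Their Stokes decompositions are given by mutations of the Beilinson collection \cite[\S5]{GGI}, so they have integral atoms of rank one.

Let $C$ be a curve of positive genus. The only curve class contributing to the quantum product of $C\times\PP^1$ is the fibre. The quantum algebra is free of rank two over the local ring $H(C)$, so there are at most two eigenvalues. At $\tau=0$ the connection is the tensor product of those of the factors. Hence $C\times\PP^1$ has two integral atoms $K(C)$.

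By Proposition~\ref{prop:blowup} and the classification of surfaces, every variety of dimension at most two has integral atoms of the stated kinds. Apply Proposition~\ref{prop:blowup} along a weak factorization~\cite{AKMW} of a birational map $\PP^4\dashrightarrow X$. We find that $X$ has integral atoms, and that each of them is an atom of $\PP^4$ or of a centre. Lemma~\ref{lem:stokes}(3) gives the decomposition.
\end{proof}

\section{The Rationality Obstruction}\label{sec:obstruction}

Let $X$ be of one of the four types. Put $r=\dim V_X$ and $V_\ZZ=V_X\cap H^4(X,\ZZ)$. The lattice $B_X$ is primitive, so $|\operatorname{disc}V_\ZZ|=|\operatorname{disc}B_X|$. Besides Table~\ref{tab}, we use two facts from \cite[Proposition~2.1, Lemma~4.2 and \S4.3]{Fay}. The monodromy of the family is trivial on $V_X^\perp$ and Zariski dense in $O(V_X)$. Every eigenvalue of small quantum multiplication by $H$ has multiplicity at most $r+3$.

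Put $m=2$ in type \kt{b8}, and $m=3$ in types \kt{b11} and \kt{c6}.

\begin{proposition}\label{prop:necessary}
Suppose that $X$ is rational. Then $X$ is not of type \kt{c1}. Moreover, there are $\beta\in B_X^\vee$ and $a\in A_X$ with
$$m\beta\in B_X,\qquad \beta^2\in\ZZ,\qquad a\cdot\beta\notin\ZZ.$$
One may use the same $\beta$ for all rational members of the family.
\end{proposition}

\begin{proof}
Gromov--Witten invariants are preserved by monodromy, and hence by $O(V_X\otimes\CC)$. So $F^\theta(g\tau)=gF^\theta(\tau)$ for $g$ near the identity of this group. By Lemma~\ref{lem:stokes}(1), the Stokes decomposition at a general $\tau$ is therefore stable under $SO(V_X\otimes\CC)$. Consequently one summand contains $V_X$, and the others lie in $V_X^\perp$. Let $A\subset K(X)$ be the lattice of the first summand. Then $\rk A\le r+3$. By Proposition~\ref{prop:criterion}, $A\simeq K(S)$ for a surface with $K_S$ nef and $p_g(S)=h^{3,1}(X)\ge2$. In particular $K_S$ is not numerically trivial.

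Let $\pr$ be the orthogonal projection to $V_X$. For $v\in V_X$ and $x\in K(X)$ we have
$$\chi(v,x)=\chi(x,v)=v\cdot\pr(x),\qquad \pr(x)=-\pr(c_2(x)).$$
Since $X$ is simply connected, its seventh integral cohomology group vanishes. The Atiyah--Hirzebruch spectral sequence then lifts every class of $H^4(X,\ZZ)$ to $K(X)$. So $\pr(A)=\pr(K(X))=V_\ZZ^\vee$. As $A$ is unimodular, $A\cap V_X=V_\ZZ$.

The Serre operator $\mathsf S$ of $A$ is defined by $\chi(x,y)=\chi(y,\mathsf Sx)$, so it fixes $V_X$. On $K(S)$ it is multiplication by $e^{K_S}$. Its fixed space is $K_S^\perp\oplus\QQ[\mathrm{pt}]$, where $K_S^\perp\subset H^2(S,\QQ)$, and on this space $\chi(x,y)=-c_1(x)c_1(y)$. Since $V_X$ is nondegenerate, $c_1$ embeds it in $K_S^\perp$, reversing the sign of the form. But $\dim K_S^\perp=\rk A-3\le r$. Hence $V_X\simeq K_S^\perp$, so $K_S^2>0$ and $b_2(S)=r+1$. Noether's formula gives
$$K_S^2=9+12h^{3,1}(X)-r-8q(S).$$
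In type \kt{c1} this makes $K_S^2$ equal to $9$ or $1$. But $K_S^2$ must agree with $|\operatorname{disc}V_\ZZ|=21$ modulo rational squares, a contradiction.

In type \kt{b8} we get $K_S^2=3$, and in types \kt{b11} and \kt{c6} we get $K_S^2=1$. Let $\Lambda\subset V_X$ correspond to the integral classes in $K_S^\perp$. It is an integral overlattice of $V_\ZZ$ with $|\operatorname{disc}\Lambda|=K_S^2$, so its index is $m$. The class $[\mathrm{pt}]$ lies in the image of $\mathsf S-1$ over $\QQ$, and hence in $V_X^\perp$. Thus $\Lambda=\pr(A\cap\ker(\mathsf S-1))$, and this description is invariant under deformations of $X$.

Take $v\in\Lambda\setminus V_\ZZ$, and $t\in\QQ$ with $v+t[\mathrm{pt}]\in A$. Then $t\notin\ZZ$, since $v\notin A$. Let $e\in A$ be the Hodge class corresponding to $\cO_S$, and put $a=c_2(e)\in A_X$. The integer $\chi(e,v+t[\mathrm{pt}])$ equals $t-a\cdot v$, so $a\cdot v\notin\ZZ$. Finally choose $\beta\in B_X^\vee$ with $v+\beta\in H^4(X,\ZZ)$. It has the required properties.
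\end{proof}

\section{Sextic del Pezzo Fibrations and Trivectors}\label{sec:dp}

\begin{lemma}\label{lem:dp6}
Let $\mathcal Z$ be a smooth projective fourfold fibred over a rational surface with function field $k$. Suppose that the generic fibre is $k$-birational to a smooth sextic del Pezzo surface $Z$. If the degrees on a general fibre of the Hodge classes in $H^4(\mathcal Z,\ZZ)$ have greatest common divisor prime to $6$, then $\mathcal Z$ is rational.
\end{lemma}

\begin{proof}
Over a cubic \'etale $k$-algebra, $Z$ maps onto a conic $C$. Over a quadratic one, it maps birationally onto a Severi--Brauer surface $P$. The surface $Z$ is $k$-rational if both are split \cite[\S3]{AHTV}.

Take a Hodge class of degree $d$. We work over each field factor of these algebras, on smooth projective models over $\CC$. Pushing the class forward to the model of $C$ gives a Hodge class in $H^2$. By the Lefschetz $(1,1)$ theorem, $C$ has a divisor of degree $d$. Likewise, pushing forward to $P$ and applying the incidence correspondence gives a divisor of degree $d$ on the dual surface $P^\vee$. So $d$ kills both Brauer classes, whose orders divide $2$ and $3$.
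\end{proof}

\begin{lemma}\label{lem:x18}
Let $\mathcal M\to\PP^1$ be a smooth projective fourfold whose generic fibre $M$ is a prime Fano threefold of genus $10$. If some Hodge class in $H^4(\mathcal M,\ZZ)$ has anticanonical degree prime to $3$ on a general fibre, then $\mathcal M$ is rational.
\end{lemma}

\begin{proof}
Rational points are dense in $M$, by \cite{GHS} and \cite[IV.6.10]{Kol}. Blow up a general one, with exceptional divisor $E$. After a flop, the pencil $|-K_M-3E|$ is a fibration in sextic del Pezzo surfaces \cite{Tak}, \cite[Theorem~4.5.8]{IP}. The given class has degree prime to $3$ on these surfaces, and a general line in $E$ has degree $3$. Apply Lemma~\ref{lem:dp6}.
\end{proof}

Let $\Omega$ be an alternating $3$-form on a $9$-dimensional space $V_9$. Let $u\in V_9$ be such that $\sigma=\Omega(u,\cdot,\cdot)$ has rank $6$, and let $J\ni u$ be the kernel of $\sigma$. The $\sigma$-isotropic $6$-spaces $U_6\supset J$ form $\LG(3,6)$. Define
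$$M(\Omega,u)=\{U_6\in\LG(3,6):\ \Omega|_{U_6}\text{ is decomposable}\}.$$
The form $\Omega|_{U_6}$ descends to the $5$-space $U_6/u$, so this locus is cut out by five Pfaffians.

\begin{proposition}\label{prop:trivector}
Assume that
\begin{enumerate}
\item[(i)] no $3$-space $P\subset V_9$ satisfies $\Omega(P,P,V_9)=0$;
\item[(ii)] $\Omega(k,\cdot,\cdot)$ has rank at least $6$ for every nonzero $k\in J$.
\end{enumerate}
Then $M=M(\Omega,u)$ is a smooth prime Fano threefold of genus $10$, and $-K_M$ is the Pl\"ucker class.
\end{proposition}

\begin{proof}
Let $U_6\in M$. Any three $2$-forms on $U_6$ have a common isotropic $3$-space, since $\sigma_{2,1}^3=2$ on $\Gr(3,6)$. If $\Omega|_{U_6}$ vanished, the three forms given by $V_9/U_6$ would thus contradict (i). So $\Omega|_{U_6}$ has a $3$-dimensional kernel $R\ni u$.

A nonzero conormal vector to the cone of decomposable forms at $\Omega|_{U_6}$ has the shape $p_1\wedge p_2\wedge p_3$, where $R\subset\langle u,p_1,p_2,p_3\rangle\subset U_6$. The form $\Omega(p_{i+1},p_{i+2},\cdot)$ vanishes on $U_6$, so it equals $\sigma(t_i,\cdot)$ for some $t_i\in U_6/J$. The conormal vector annihilates the tangent space of $\LG(3,6)$ exactly when $\sum\bar p_it_i=0$ in $\Sym^2(U_6/J)$. Suppose that it does. There are three cases.
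\begin{itemize}
\item The $\bar p_i$ are independent. Then $t_i=\eta_{i+1}\bar p_{i+2}-\eta_{i+2}\bar p_{i+1}$ for scalars $\eta_i$, and the span of the $p_i-\eta_iu$ violates (i).
\item We have $p_3\in J$, and $\bar p_1,\bar p_2$ are independent. Then $t_1=\eta\bar p_2$ and $t_2=-\eta\bar p_1$. The kernel of $\Omega(p_3+\eta u,\cdot,\cdot)$ contains $u,p_1,p_2,p_3$, which violates (ii).
\item We have $p_2,p_3\in J$. Then $t_1=0$, and $J$ violates (i).
\end{itemize}
Hence $M$ is smooth of codimension three at each of its points.

Let $\mathcal G$ be the bundle $U_6/u$, an extension of the tautological bundle $\cS$ by $\cO^2$. The Pfaffian resolution is
$$0\to\cO(-3)\to\mathcal G^\vee(-2)\to\mathcal G(-1)\to\cO\to\cO_M\to0.$$
By Bott's theorem, the bundles $\cO(-1)$, $\cO(-2)$, $\cO(-3)$, $\cS$, $\cS(-1)$, $\cS^\vee(-1)$ and $\cS^\vee(-2)$ on $\LG(3,6)$ are acyclic. So $h^0(\cO_M)=1$, $\omega_M=\cO_M(-1)$ and $h^0(\cO_M(1))=12$. Thus $M$ is a Fano threefold of degree $18$.

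To find its Picard rank, vary $\Omega$ with $\sigma$ fixed. The pairs $(\Omega,U_6)$ with $\Omega|_{U_6}$ nonzero and decomposable form a locally trivial fibration over $\LG(3,6)$. Its fibre is the product of an affine space with the punctured cone over $\Gr(2,5)$, which has trivial Picard group. So the generic member of the family has Picard rank one over its field of definition. If its geometric Picard rank were larger, its degree would be $12$, $20$, $24$, $28$, $30$ or $48$ by \cite[Theorem~1.2]{Pro}. Hence every smooth member has Picard rank one.
\end{proof}

\section{Rationality of K\"uchle Fourfolds}\label{sec:rational}

\subsection{Method}
Let $N$ be a $c$-dimensional space of Pl\"ucker linear forms cutting out $X$ in $Y$. For $0\neq h\in N$, let $Y_h$ be the corresponding hyperplane section of $Y$. If $c=2$, then $Y_h$ is smooth along the ample divisor $X$. So it has finitely many singular points, and none for general $h$.

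Since $-K_X=H$ generates $\operatorname{Pic}X$, the fourfold $X$ contains no threefold of degree less than $H^4$ and is not covered by lines. In particular, a rational map on $X$ whose fibres are linear spaces is generically injective.

The next lemma lets us impose genericity conditions on $N$.

\begin{lemma}\label{lem:move}
Let $W\supset N$ be a space of linear forms, let $\Xi\subset\Gr(c,W)$ be closed of codimension greater than $c$, and let $a\in A_X$. Suppose that $X'$ is rational whenever $N'\notin\Xi$ is close to $N$ and $a$ remains a Hodge class on $X'$. Then $X$ is rational.

The codimension condition holds for the set of $N'$ contained in a closed cone $\Delta\subset W$ that contains no hyperplane.
\end{lemma}

\begin{proof}
The Hodge locus of $a$ is defined near $N$ by $h^{1,3}(X)=c$ equations, so none of its components lies in $\Xi$. The rational members form a countable union of closed subsets~\cite{KT}. By Baire's theorem, one of these subsets contains a component through $N$.

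For the last assertion, recall that the $j$-planes in a variety of dimension $d$ form a family of dimension at most $(j+1)(d-j)$, with equality for $j>0$ only when the variety is linear.
\end{proof}

We transfer Hodge classes as follows. Let $Z$ be the generic fibre, over a field $k$, of a fibration of a smooth projective fourfold. Suppose that $d=\dim Z$ is $2$ or $3$. A $d$-cycle $\Gamma$ on $X_k\times_kZ$ spreads out to a correspondence. This sends $a\in A_X$ to an integral Hodge class whose degree, or anticanonical degree, on a general fibre is
\begin{equation}\label{eq:transfer}
a\cdot\Sigma,\qquad \Sigma=\pr_{X*}\bigl(\Gamma\cdot(-K_Z)^{d-2}\bigr).
\end{equation}
Our cycles $\Gamma$ will be localized top Chern classes, so no transversality is needed to compute $\Sigma$.

\subsection{K\"uchle fourfolds of type \kt{b8}}

\begin{proposition}\label{prop:b8}
If $X$ has type \kt{b8} and $a\cdot c_2(\cS)$ is odd for some $a\in A_X$, then $X$ is rational.
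\end{proposition}

\begin{proof}
Here $Y=\operatorname{OG}(2,7)$. The isotropic $3$-spaces $U_3$ form a quadric $Q^6$. Let $\xi$ be its hyperplane class, and write $\xi^3=\tau+\tau'$ as the sum of the two classes of linear $3$-spaces. With a suitable labelling, $c(U_3^\vee)=1+2\xi+2\xi^2+2\tau$.

For a general $2$-form $h$, the locus $T_h=\{U_3:h|_{U_3}=0\}$ is a smooth threefold with $-K=2\xi$. Its class is $c_3(\wedge^2U_3^\vee)=2\tau+4\tau'$, so it has degree $6$ and $T_h\cdot\tau'=2$. A maximal torus of $SO_7$ acts on it with finitely many fixed points. Each component is therefore a del Pezzo threefold with $b_3=0$, and has degree at least $5$. Hence $T_h$ is connected. The closure of the set of forms $h$ for which these properties fail is $SO_7$-invariant, so it contains no hyperplane. By Lemma~\ref{lem:move}, we may assume that they hold for general $h\in N$.

Consider
$$\mathcal P=\{(U,U_3)\in X\times Q^6:U\subset U_3\},\qquad \mathcal T=\{(h,U_3)\in\PP(N)\times Q^6:U_3\in T_h\}.$$
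The first is a $\PP^1$-bundle over $X$. Every component of the second has dimension at least five. If $N\to\wedge^2U_3^\vee$ has rank $\rho$, then the points $U\subset U_3$ of $X$ form a $\PP^{2-\rho}$. So $\mathcal P$ and $\mathcal T$ are isomorphic over the locus $\rho=2$.

The lines on $X$ form a family of dimension at most three, since they do not cover $X$ and $X$ contains no $\PP^3$. Each line determines its $U_3$. Hence the locus $\rho\le1$ has dimension at most four in $\mathcal T$, and $\mathcal T$ is irreducible and birational to $\mathcal P$.

Fix a general $U_3^0$, and let $\Theta=\{U_3:U_3\cap U_3^0\ne0\}$ be the corresponding tangent hyperplane section of $Q^6$. The preimage $\mathcal P_\Theta$ maps isomorphically to $X$ away from the locus $U\cap U_3^0\neq0$. By Kleiman's transversality theorem, that locus has codimension two, and $\mathcal P_\Theta$ is birational to both $X$ and $\mathcal T_\Theta$. For the same reason, the generic fibre of $\mathcal T_\Theta\to\PP(N)$ is a smooth sextic del Pezzo surface. A linear space of class $\tau'$ in $\Theta$ cuts a zero-cycle of degree $2$ on it.

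On $\mathcal P_\Theta$, the condition $h|_{U_3}=0$ is the vanishing of a section of $\cS^\vee\otimes(U_3/U)^\vee$. The second Chern class of this bundle is $c_2(\cS)+2\xi(2\xi-H)$. So \eqref{eq:transfer} holds with $\Sigma\equiv c_2(\cS)\pmod2$, and Lemma~\ref{lem:dp6} applies.
\end{proof}

\subsection{K\"uchle fourfolds of type \kt{c6}}

\begin{proposition}\label{prop:c6}
If $X$ has type \kt{c6} and $a\cdot c_2(\cQ)$ is prime to $3$ for some $a\in A_X$, then $X$ is rational.
\end{proposition}

\begin{proof}
The variety $Y$ parametrizes the $3$-spaces in $V_7$ that are isotropic for a general pencil $\langle\omega_0,\omega_1\rangle$ of $2$-forms. All members of the pencil have rank $6$. Let $k$ span $\ker\omega_0$, and put $\lambda=\omega_1(k,\cdot)\ne0$ and $V_5=\ker\lambda/k$. On $V_9=V_7\oplus\langle u,u'\rangle$, consider
$$\Omega_h=h+u^*\wedge\omega_0+u'^*\wedge\omega_1.$$
Then $J=\langle u,u',k\rangle$.

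\emph{The hypotheses of Proposition~\ref{prop:trivector}.}
Suppose that $P$ violates (i). If $P$ met $\langle u,u'\rangle$, it would contain this plane and a common kernel vector of $\omega_0$ and $\omega_1$, which does not exist. So $P$ is the graph of two linear forms $\eta_0,\eta_1$ on some $U\in Y$. Then $h+\eta_0\wedge\omega_0+\eta_1\wedge\omega_1$ vanishes on $\wedge^2U\otimes V_7$, so $Y_h$ is singular at $U$. Thus (i) holds for general $h\in N$.

Condition (ii) fails only if $h(k,\cdot,\cdot)|_{V_5}$ has rank at most two modulo $\langle\omega_0,\omega_1\rangle$. Such forms lie in an irreducible cone of dimension at most $9$ that spans $\wedge^2V_5^\vee$. By Lemma~\ref{lem:move}, we may assume (ii) for general $h\in N$. We obtain a fibration $\mathcal M\to\PP(N)$ with general fibre $M(\Omega_h,u)$.

\emph{The birational map.}
The locus $Y^k=\{U\in Y:k\in U\}$ is a linear section of $\Gr(2,V_5)$ of dimension $4$ and degree $5$. So $D=X\cap Y^k$ is a surface. For general $U\in X$ we have $k\notin U$. We also have $\lambda|_U\ne0$, since otherwise $\Gr(3,U+k)\subset Y$ and $U$ lies on a line of $X$. Put $U_2=U\cap\ker\lambda$. The line
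$$\ell_U=\{U':U_2\subset U'\subset U+k\}$$
lies in $Y$ and not in $X$. Hence it lies in $Y_h$ for a unique $h=h(U)\in\PP(N)$. The restriction of $\Omega_h$ to $U+J$ is divisible by the two linear forms on $U+k$ that define $U_2$. So $U+J\in M(\Omega_h,u)$. The map $U\mapsto U+k$ has linear fibres, and is therefore generically injective.

Suppose that $h(U)$ is constant. Then the lines $\ell_U$ cover $Y_h$. A general one avoids the singular points: otherwise every $U$ meets a fixed $U_0$ in a plane, and $U\mapsto U\cap U_0$ has linear fibres of positive dimension. So these lines are free, and they fill a four-dimensional component of the space of lines on $Y_h$. But they all meet $Y^k\cap Y_h$, which has codimension two. This contradicts \cite[II.3.7]{Kol}. Hence $h(U)$ varies, and $X$ is birational to $\mathcal M$.

\emph{The degree.}
Resolve the ideal of $D$ by $\nu\colon\widehat X\to X$, and let $E$ be the inverse image of $D$. Then $U+k$ extends to a subbundle $U_4$ with $U_4/U=\cO(E)$. On the bundle of planes $U_2\subset U$ over $\widehat X$, impose $\omega_1(U_2,U_4)=0$ and $h(U_2,U_2,U_4)=0$. These conditions define a section of $U_2^\vee(-E)\oplus(\det U_2^\vee)(-E)$, whose zero locus maps to $X\times M(\Omega_h,u)$. Its top Chern class pushes forward to $H-2E$ on $\widehat X$, and $-K_M$ pulls back to $H-E$. As $D$ is a local complete intersection,
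$$\Sigma=\nu_*\bigl((H-2E)(H-E)\bigr)=H^2-2[D].$$
From $D\cdot H^2=5$ and $D\cdot c_2(\cQ)=3$ we get $[D]=2c_2(\cQ)-H^2$. So $\Sigma=3H^2-4c_2(\cQ)$, and Lemma~\ref{lem:x18} applies.
\end{proof}

\subsection{K\"uchle fourfolds of type \kt{b11}}
Take $V_8=\mathfrak{sl}_3$ and $\omega(x,y,z)=\operatorname{tr}([x,y]z)$. Then $Y$ is the variety of abelian planes in $V_8$~\cite{IM}. There are no abelian $3$-spaces. The non-regular elements form a fourfold $\mathfrak S\subset\PP(V_8)$, an isomorphic projection of the Segre variety $\PP^2\times\PP^2$.

For $k\in\mathfrak S$, the centralizer $\mathfrak z(k)$ has dimension $4$ and gives a plane
$$\Pi_k=\{U:k\in U\subset\mathfrak z(k)\}\subset Y.$$
These planes cover $Y$ and have $c_1(\cN_{\Pi_k/Y})=0$. So the normal bundle is trivial for general $k$. Every line of $Y$ lies in one of them.

\begin{proposition}\label{prop:b11}
If $X$ has type \kt{b11} and $a\cdot c_2(\cQ)$ is prime to $3$ for some $a\in A_X$, then $X$ is rational.
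\end{proposition}

\begin{proof}
\emph{Choice of a line.}
A plane $\Pi_k\subset X$ has normal Chern class $(1+H)^{-2}$, and hence self-intersection $3$. Two distinct such planes meet in at most one reduced point. So $X$ contains only finitely many of them. On the other hand, the lines on $X$ sweep out a divisor, because the coefficient of $qH$ in $H\star H$ is nonzero \cite[Proposition~4.6]{Fay}. We can therefore choose a line
$$\ell_0=\{U:u\in U\subset J\}\subset X\qquad\text{with }\Pi_u\not\subset X.$$
Write $J=\langle u,k_1,k_2\rangle$ and $\lambda=\omega(k_1,k_2,\cdot)\neq0$.

The set $C=\PP(J)\cap\mathfrak S$ has dimension at most one. Indeed, the planes in $\mathfrak S$ are its rulings, and no element of a ruling commutes with the whole ruling. Let $W$ be the space of linear forms vanishing on $\ell_0$. For $k\in C\setminus\{u\}$, vanishing on $\Pi_k$ imposes two conditions on $W$. For distinct $k,k'$ the four conditions are independent. Indeed, a relation $k\wedge w+k'\wedge w'\in u\wedge J$ forces $w,w'\in J$, and $\mathfrak z(k)\cap J=\langle u,k\rangle$.

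So the closure of the set of forms vanishing on one of these planes contains no hyperplane. The forms vanishing on infinitely many have codimension at least four. By Lemma~\ref{lem:move}, we may assume that a general $h\in N$ vanishes on no $\Pi_k$ with $k\in C$, and that each nonzero $h\in N$ vanishes on only finitely many. A point $U\in X$ with $U\cap J\ne0$ lies on $\ell_0$ or on one of these planes. Hence the complement of
$$X^\circ=\{U\in X:U\cap J=0\}$$
has dimension at most one.

\emph{The hypotheses of Proposition~\ref{prop:trivector}.}
On $\widetilde V=V_8\oplus N$, let $\Omega$ be the $3$-form with $\Omega(N,N,\cdot)=0$ and
$$\Omega(x,y,w+h)=\omega(x,y,w)+h(x,y)\qquad(x,y,w\in V_8,\ h\in N).$$
Let $\Omega_h$ be its restriction to $V_8\oplus\CC h$. For $k\in\mathfrak S$, the form $\Omega_h(k,\cdot,\cdot)$ has rank $6$ unless $\Pi_k\subset Y_h$. So for general $h$, condition (ii) holds and $J$ is the kernel of $\Omega_h(u,\cdot,\cdot)$.

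A $3$-space violating (i) has the form $U\oplus\langle w+h\rangle$ with $U\in Y$. Then $h+\omega(w,\cdot,\cdot)$ vanishes on $U\wedge V_8$, so $Y_h$ is singular at $U$. Thus (i) also holds for general $h$. Again we obtain a fibration $\mathcal M\to\PP(N)$ with general fibre $M(\Omega_h,u)$.

\emph{The birational map.}
The linear forms vanishing on $X$ are those in $N+\omega(V_8,\cdot,\cdot)$. Nonzero forms in the second summand have rank at least four. So this space cannot contain the $7$-dimensional space $\lambda\wedge V_8^\vee$, and $\lambda|_U\neq0$ for general $U\in X$. Write $U=\langle x,y\rangle$ with $\lambda(x)=0$, and put
$$U_5=U\oplus J,\qquad \cW_U=u\wedge U+x\wedge J.$$
The kernel of $\omega|_{U_5}$ is $\langle u,x\rangle$. So $\Omega$ pairs the $4$-space $\cW_U$ with the $5$-space $\widetilde V/U_5$. Let $w+h$ be a nonzero vector orthogonal to $\cW_U$, and put $U_6=U_5+\langle w+h\rangle$. Then $u$ and $x$ lie in the kernel of $\Omega|_{U_6}$, so $U_6\in M(\Omega_h,u)$.

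We claim that, for each fixed $h\ne0$ and general $U$, the pairing of $\cW_U$ with $(V_8\oplus\CC h)/U_5$ is perfect. Otherwise, let $t\,u\wedge y+x\wedge y_1$ be a nonzero element of its kernel, with $y_1\in J$. Then
$$U_s=\langle x+stu,\ y+sy_1\rangle\in Y_h\qquad\text{for all }s\in\CC.$$
If $t=0$, then $x\in\mathfrak S\cap\PP(\ker\lambda)$. If $y_1\in\CC u$, then $U$ meets $\mathfrak z(u)$. In either case we get a rational map from $X$ to a threefold with linear fibres, which is impossible.

So the $U_s$ form a conic, which meets $\ell_0$ at $s=\infty$. These conics sweep out either $X$ or $Y_h$. Since $U_s+J=U_5$ varies with $U$, a general one avoids the singular points of $Y_h$. After blowing up $\ell_0$, its anticanonical degree is at most $2-2$ in the first case and $4-3$ in the second. But a general member of a covering family of rational curves has anticanonical degree at least two. This proves the claim.

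By the claim, $w+h$ is unique up to scale, and $h=h(U)$ is nonzero and nonconstant in $\PP(N)$. From $U_6$ we recover $U_5=U_6\cap V_8$. Any other point of $X^\circ$ with the same $U_5$ has the form $\langle x+tu,y+y_1\rangle$. Then $t\,u\wedge y+x\wedge y_1$ lies in the kernel of the pairing, and so vanishes. Hence $X$ is birational to $\mathcal M$.

\emph{The degree.}
Over $X^\circ$, choose $x\in\PP(\cS)$ and $w+h\in\PP(\widetilde V/U_5)$, with relative hyperplane classes $\xi$ and $\eta$. Impose successively $\lambda(x)=0$, orthogonality to $\cW$, and the condition that $h$ lie on the generic line of $N$. The zero locus maps to $X\times M$, and $-K_M$ pulls back to $H+\eta$.

The bundle $\cW$ is an extension of $\cO(-\xi)^{\oplus2}$ by $\cS$. So the pushforward of $\eta^jc_4(\cW^\vee(\eta))$ to $\PP(\cS)$ is the part of degree $j$ of $(1+\xi)^2c(\cS^\vee)c(\cS)$. Therefore $\Sigma$ is the pushforward to $X$ of
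$$\xi\bigl(2H\xi+\xi^2+2c_2(\cS)-H^2\bigr).$$
This gives $\Sigma=2H^2+c_2(\cS)=3H^2-c_2(\cQ)$. The complement of $X^\circ$ has codimension at least three, so it does not affect this class. Lemma~\ref{lem:x18} applies.
\end{proof}

\section{Hodge Loci and the Classification}\label{sec:results}

\begin{proposition}\label{prop:density}
In types \kt{b8}, \kt{b11} and \kt{c6}, let $\mathcal B$ be a small ball in the parameter space, centred at a smooth $X$. Every coset of $6H^4(X,\ZZ)$ contains a class that becomes a Hodge class somewhere in $\mathcal B$. In type \kt{b11}, the period map has generic rank at least four.
\end{proposition}

\begin{proof}
We choose a surface $T\subset Y$ as follows.
\begin{itemize}
\item In type \kt{b8}, $T=\Gr(2,U_3)$ is a plane. Its normal bundle is filtered by $\cO^3$ and $\cS^\vee$.
\item In type \kt{c6}, $T=\{U\in Y:v\in U\}$ for general $v$. It is a smooth quadric surface, with normal bundle $\cQ|_T$ filtered by $\cO(1,0)\oplus\cO(0,1)$ and $\cO^2$.
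\item In type \kt{b11}, $T=\Pi_k\sqcup\Pi_{k'}$ for general $k,k'$. Its normal bundle is trivial.
\end{itemize}
In each case $H^1(\cN_{T/Y})=H^0(\cN_{T/Y}(-1))=0$, and $T$ is linearly normal.

In the first two cases $T$ is cut out by linear forms. In the third, $\mathfrak z(k)\cap\mathfrak z(k')$ has dimension one. The Pl\"ucker relations then show that the span of $T$ meets $Y$ in the reduced union of $T$ and a line joining the two planes. In every case, the points where this base scheme has embedding dimension $e$ form a set of dimension at most $4-e$. The usual Bertini count shows that a general $X\supset T$ is smooth.

Let $T'$ be a component of $T$. Bloch's semiregularity map~\cite{Blo} from $H^1(\cN_{T'/X})$ to $H^{1,3}(X)$ is dual to the restriction $H^1(T_X(-1))\to H^1(\cN_{T'/X}(-1))$. Precompose this restriction with the connecting map $H^0(\cO_X^c)\to H^1(T_X(-1))$. The result is injective, because $H^0(\cN_{T'/Y}(-1))=0$. As $h^{3,1}(X)=c$, the semiregularity map is surjective.

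The obstruction map $H^0(\cO_X(1))^c\to H^1(\cN_{T/X})$ is also surjective, by linear normality and $H^1(\cN_{T/Y})=0$. Hence the derivative of the classes $[T']$ maps the tangent space of the family onto $\bigoplus_{T'}H^{1,3}(X)$. In type \kt{b11} this gives the rank bound.

In all three types it verifies Green's density criterion \cite[\S5.3.4]{Voi}, which therefore holds on a dense Zariski open set. So the classes that acquire type $(2,2)$ somewhere in $\mathcal B$ contain a nonempty open cone of $V_X\otimes\RR$. Every coset of $6H^4(X,\ZZ)$ has an element whose projection lies in this cone.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) is contained in Proposition~\ref{prop:necessary}. The conditions in (2) and (3) are sufficient by Propositions~\ref{prop:b8}, \ref{prop:c6} and \ref{prop:b11}. The Chern classes in these conditions are primitive in $H^4(X,\ZZ)$, so density follows from Proposition~\ref{prop:density}.

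For necessity, we identify the class $\beta$ of Proposition~\ref{prop:necessary}, which is nonzero in $B_X^\vee/B_X$.
\begin{itemize}
\item In type \kt{b8}, the three elements of order two have squares $2$, $\frac32$ and $\frac{13}2$ modulo $\ZZ$. So $\beta\equiv\frac12c_2(\cS)$.
\item In type \kt{c6}, the group is $\ZZ/9$. So $\beta\equiv\pm\frac13c_2(\cQ)$.
\item In type \kt{b11}, the elements are $\frac13(xe_2+y(e_1+e_3))$, with square $x^2+\frac23y(2x+y)$. So $\beta\equiv\pm\frac13c_2(\cQ)$ or $\beta\equiv\pm\frac13e_2$.
\end{itemize}
It remains to exclude $\pm\frac13e_2$. Since $\beta$ is the same for all rational members, it suffices to find one rational $X$ of type \kt{b11} with $A_X\cdot e_2\subset3\ZZ$.

By Proposition~\ref{prop:density}, the Hodge loci of classes $a$ with
$$a\cdot c_2(\cQ)\equiv1,\qquad a\cdot e_2\equiv0\pmod3$$
are dense. Consider the components that meet the open set where the period map has maximal rank. Their period images have positive dimension, and codimension at most two in the full period image.

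Suppose that the very general point of such a component has two independent Hodge classes in $V_X$. Then its Mumford--Tate domain has codimension at least four, so the component is atypical in the sense of Baldi--Klingler--Ullmo. By \cite[Theorem~3.1]{BKU}, atypical components of positive period dimension are not Zariski dense when the generic adjoint Mumford--Tate group is simple. Here that group is $PSO(V_X)$, which is simple.

Hence there is an $X$ carrying such a Hodge class $a$, with $A_X/B_X\simeq\ZZ$. It is rational by Proposition~\ref{prop:b11}. Both $c_2(\cQ)$ and $e_2$ pair with $B_X$ into $3\ZZ$. The first congruence therefore shows that $a$ generates $A_X/B_X$ modulo $3$, and the second gives $A_X\cdot e_2\subset3\ZZ$.
\end{proof}

\end{document}
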